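\documentclass[onecolumn,nofootinbib,amsmath,amssymb]{revtex4-1}
\usepackage{amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\title{Exact scaling of Burgers turbulence with power-law forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Renormalisation-group studies of the randomly driven Burgers equation predict a continuum of scale-invariant stationary states. We determine their equal-time scaling without truncation or closure. For a potential force that is white in time and has spectrum $p^\beta$, with $-2-d<\beta<2-d$ in any dimension $d$, we prove that the roughness exponent is $\chi=(4-d-\beta)/3$. For $\chi>1$, the velocity structure functions of all orders $q>0$ have the bifractal exponents $\min\{q(\chi-1),1\}$. The energy spectrum has exponent $\min\{2\chi-1,2\}$. In particular, Kolmogorov's $5/3$ law holds at $\beta=-d$, with neither an anomalous nor a logarithmic correction. The bounds are uniform in the viscosity and in the ultraviolet cutoff.
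\end{abstract}

\maketitle

%=====================================================================
\section{Introduction}

Since Kolmogorov's work of 1941 \cite{K41}, turbulent flows have been characterised by the power laws of their velocity correlations. Dimensional analysis suggests values for the exponents, but rare intense structures can change them. The Burgers equation \cite{BK} is among the simplest models in which both effects occur. A force with a power-law spectrum imposes a scaling on every length, and shocks compete with it.

Mathey, Gasenzer and Pawlowski \cite{MGP} studied this model with truncated functional renormalisation-group (RG) equations. They found a continuum of fixed points and, for roughness exponents $1<\chi<3/2$, a direct energy cascade. The exponents for strongly non-local forcing remained undetermined. Their Kolmogorov-type spectrum contained an unknown anomalous correction.

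Here we obtain the exponents from the stochastic equation itself, by proving matching upper and lower bounds for potential forcing. The result covers $2/3<\chi<2$, which includes the whole cascade window, and it applies to moments of all orders in all dimensions. It establishes the bifractal scaling proposed on the basis of simulations in Refs.~\cite{CY,MBPF}.

Section~\ref{sec:model} gives the model, earlier results and our theorem. Section~\ref{sec:path} sets up a path-integral representation, from which the theorem is derived in Sect.~\ref{sec:scaling}. Section~\ref{sec:impl} discusses the consequences for classical and quantum turbulence. The longer estimates are proved in the appendices.

%=====================================================================
\section{Turbulence under power-law forcing}
\label{sec:model}

\subsection{Burgers and KPZ turbulence}

We consider $\partial_tv+(v\cdot\nabla)v-\nu\nabla^2v=f$ on the torus $(\mathbb R/2\pi\mathbb Z)^d$, with $v=\nabla\theta$ and $f=\nabla\dot W$. The periodic potential $\theta$ obeys the Kardar-Parisi-Zhang (KPZ) equation
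\begin{equation}
\dd\theta=\big(\nu\nabla^2\theta-\tfrac12|\nabla\theta|^2\big)\dd t+\dd W,\qquad
W=\sum_{0<|p|\le\Lambda}\sigma_p\big[B_p(t)\cos p\cdot x+B'_p(t)\sin p\cdot x\big].
\label{eq:kpz}
\end{equation}
Here $p\in\mathbb Z^d$, the $B_p,B_p'$ are independent standard Brownian motions, and $\sigma_p^2=|p|^{\beta-2}$, so that the force has spectrum $|p|^\beta$. We take $0<\nu\le1$ and $1\le\Lambda<\infty$, and define
\begin{equation}
H=\frac{2-d-\beta}{2},\qquad \chi=\frac{2+2H}{3}=\frac{4-d-\beta}{3},\qquad h=\chi-1,\qquad z=2-\chi .
\end{equation}
Then $\sigma_p^2=|p|^{-d-2H}$ and $z/2+H=2z+2H-2=\chi$.

For each $\nu$ and $\Lambda$ the velocity has a unique stationary law, under which all its Sobolev norms have finite moments \cite{B1,B2}. By uniqueness, this law is homogeneous in space. We write $\E$ for the stationary average, $\|X\|_q=(\E|X|^q)^{1/q}$, $X_\pm=\max(\pm X,0)$, and
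\begin{equation}
\delta_yv(x)=v(x+y)-v(x),\qquad \Delta_y\theta(x)=\theta(x+y)+\theta(x-y)-2\theta(x).
\end{equation}
The structure function $S_q(r)$ is the average of $\E|\delta_yv|^q$ over the sphere $|y|=r$. As in Refs.~\cite{B1,B2}, the radial spectrum is averaged over a band,
\begin{equation}
E(k)=\frac1k\sum_{k/\kappa\le|p|\le\kappa k}\E|\hat v_p|^2,
\end{equation}
where $\kappa$ is a sufficiently large constant depending on $d$ and $\beta$.

The above value of $\chi$ was predicted by perturbative RG \cite{MHKZ} and recovered by later field-theoretic work \cite{JTF,KCDW}. For $d=1$ and $\beta=-1$, Chekhlov and Yakhot \cite{CY} observed a $k^{-5/3}$ spectrum. Hayot and Jayaprakash \cite{HJ} varied $\beta$ and raised the possibility of multifractality. Mitra \emph{et al.} \cite{MBPF} argued that bifractal scaling is likely, and that the measured deviations from it come from logarithms and subleading terms. Simulations in $d=2$ left the same question open \cite{DMP}. Recent work still relies on a dimensional estimate for these exponents \cite{Taran}.

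Two lines of rigorous work are closest to ours. For a fixed smooth force, Boritchev \cite{B1,B2} proved that the structure functions have exponents $\min(q,1)$ and the spectrum has exponent $2$. His constants depend on derivatives of the force, which diverge here as $\Lambda\to\infty$. Dembin, Elboim and Peled \cite{DEP} studied ground states of discrete elastic paths in a fractional Brownian potential with $0<H<1$. They proved that the wandering exponent is $1/z$ and the energy exponent is $\chi/z$; see also Refs.~\cite{Lacoin,OPW}. These results do not concern stationary velocity fields, and Kolmogorov scaling lies at $H=1$. To our knowledge, neither the $5/3$ law nor bifractality has previously been proved for Eq.~\eqref{eq:kpz}.

\subsection{Scaling laws}

Positive constants $c,C,r_0$ may depend on $d$, $\beta$ and the exponents that appear in a statement, but never on $\nu$, $\Lambda$ or $r$. We write $A\asymp B$ for $cB\le A\le CB$.

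\begin{theorem}
Let $d\ge1$ and $-2-d<\beta<2-d$, that is, $0<H<2$. Let $q>0$, and let $r$ lie in the inertial range
\begin{equation}
\max\{\nu^{1/\chi},\,2/\Lambda\}\le r\le r_0 .
\label{eq:range}
\end{equation}
\begin{enumerate}
\item[(a)] If $qh<1$, then $\|\Delta_y\theta\|_q\asymp r^\chi$ for all $|y|=r$.
\item[(b)] If $h>0$ and $qh\ne1$, then $S_q(r)\asymp r^{\min\{qh,1\}}$. If $qh=1$, then $cr\le S_q(r)\le Cr\ln(1/r)$.
\item[(c)] If $\chi\ne3/2$, then $E(k)\asymp k^{-\min\{2\chi-1,2\}}$ for $k=1/r$.
\item[(d)] If $d=1$ and $\beta=-1$, then $S_3(r)\asymp r\ln(1/r)$, whereas $\E(\delta_rv)_+^3\asymp r$.
\end{enumerate}
\end{theorem}

%=====================================================================
\section{Path-integral approach}
\label{sec:path}

\subsection{Free energy on path space}

Fix an observation time, and let $s\in[0,1]$ denote the lag before it. Let $g$ be the potential at lag $1$, normalised to zero spatial mean. It is homogeneous and independent of the later noise increments $\dd W(s,\cdot)$. Let $\gamma$ be a Brownian path with $\gamma_0=0$ and variance $2\nu s$ per component, and denote its expectation by $\mathsf E_\gamma$. For a deterministic, continuous, piecewise linear path $\Phi$, set
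\begin{equation}
F[\Phi]=-2\nu\ln\mathsf E_\gamma\, e^{-\mathcal A(\Phi+\gamma)/2\nu},\qquad
\mathcal A(X)=g(X_1)+\int_0^1\dd W(s,X_s).
\end{equation}
The Cole-Hopf transformation and the Feynman-Kac formula \cite{BC} give $\theta(x)=F[x]$, where $x$ stands for the constant path. We write $\langle\cdot\rangle_x$ for the normalised path average with the weight appearing in $F[x]$.

The derivative of $\theta(x)$ with respect to $\dd B_p(s)$ is $\sigma_p\langle\cos p\cdot(x+\gamma_s)\rangle_x$. The same holds for $B_p'$ with the sine, and analogously for every $F[\Phi]$. Let $\E'$ average only over the modes in a set $\mathcal S$ at lags $s\le\tau$. Gaussian concentration then gives, for every $m<\infty$,
\begin{equation}
\big\|F[\Phi]-\E'F[\Phi]\big\|_m\le C\Big(\tau\sum_{p\in\mathcal S}\sigma_p^2\Big)^{1/2}.
\label{eq:conc}
\end{equation}

\subsection{Galilei invariance}

A deterministic shift $\dd W(s,\cdot)\to\dd W(s,\cdot+\phi_s)$ rotates each pair $(\dd B_p,\dd B'_p)$. It therefore preserves the law of the noise, even if it is applied to only some of the modes. We call this \emph{shift invariance}. As $g$ is homogeneous, the random functional $F[\Phi+\cdot\,]$ has the same law for every $\Phi$.

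Let $\psi^s_y(s')=y\min(s'/s,1)$. By the Cameron-Martin formula, adding $\psi_y^s$ to $\Phi$ is equivalent to adding $|y|^2/2s-y\cdot\gamma_s/s$ to the action. In particular,
\begin{equation}
F[x+\psi_y^s]=\theta(x)+\frac{|y|^2}{2s}-2\nu\ln\big\langle e^{y\cdot\gamma_s/2\nu s}\big\rangle_x .
\label{eq:tilt}
\end{equation}
The mean of the left-hand side does not depend on $y$. Taking second differences and letting $y\to0$, with Fatou's lemma, yields
\begin{equation}
\E\big[\langle(e\cdot\gamma_s)^2\rangle_x-\langle e\cdot\gamma_s\rangle_x^2\big]\le2\nu s\qquad(|e|=1).
\label{eq:thermal}
\end{equation}
This is the statistical tilt symmetry of disordered elastic systems \cite{SVBO}. The combination of shift invariance with Gaussian concentration also underlies Ref.~\cite{DEP}.

%=====================================================================
\section{Scaling in the stationary state}
\label{sec:scaling}

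\subsection{One-sided bounds}

Shocks make $\Delta_y\theta$ large and negative. As in the theory for smooth forcing \cite{B1,B2}, we therefore begin with the positive part. Define
\begin{equation}
P_q(r)=\sup_{|y|\le r}\|(\Delta_y\theta)_+\|_q,\qquad T_q(r)=\sup_{|y|\le r}\|\Delta_y\theta\|_q .
\end{equation}
By periodicity, both are constant for $r\ge\pi\sqrt d$. Homogeneity alone relates them.

\begin{lemma}
\label{lem:two}
For $q\ge1$, $\;T_q(r)\le C\sum_{i\ge0}2^{-i(1+1/q)}P_q(2^ir)$.
\end{lemma}

\begin{proof}
Fix $|y|\le r$. Put $u(n)=\theta((n+1)y)-\theta(ny)$ and $X_j=u(0)-u(2^j)$, so that $X_0=-\Delta_y\theta(y)$. Let $b_j=\|(X_j)_+\|_q$ and $n_j=\|(X_j)_-\|_q$.

Compare $u(0)$ and $u(2^j-1)$ with the mean of $u$ over $0\le n<2^j$ by repeatedly halving the averaging interval. This writes $-X_j$ as a positive combination of second differences. For each $i<j$ there are two with step $2^iy$ and coefficient $2^{-i-1}$. One more, $u(2^j)-u(2^j-1)$, has step $y$. Hence
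\begin{equation}
n_j\le2\sum_{i\le j}2^{-i}P_q(2^ir).
\label{eq:nj}
\end{equation}
Next, $X_{j+1}=X_j+X_j'$, where $X'_j$ is a translate of $X_j$. Therefore
\begin{equation}
\big[(X_j)_+^q+(X'_j)_+^q\big]^{1/q}\le(X_{j+1})_++(X_j)_-+(X_j')_- ,
\label{eq:super}
\end{equation}
and $2^{1/q}b_j\le b_{j+1}+2n_j$. The $b_j$ are bounded, so iteration gives
\begin{equation}
b_j\le2\sum_{l\ge j}2^{-(l-j)/q}n_l .
\label{eq:bj}
\end{equation}
Now insert Eq.~\eqref{eq:nj} and use $\|\Delta_y\theta\|_q\le b_0+n_0$.
\end{proof}

The dynamics enters through two estimates, both proved in App.~\ref{app:one}.

\begin{prop}
\label{prop:rough}
Let $0<a<1$, $a\le H$ and $\chi_a=(2+2a)/3$. If $q\ge2$ and $q(\chi_a-1)<1$, then $P_{q/a}(r)\le Cr^{\chi_a}$.
\end{prop}

For $H\ge1$, sweeping by the large-scale force prevents this bound from reaching $\chi$. The second estimate treats the large scales separately.

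\begin{prop}
\label{prop:shell}
Let $0<\tau\le1$ and $L\ge r$. Let $\Phi$ be constant on $[\tau,1]$, with $|\Phi|\le r$ everywhere. Then
\begin{equation}
F[\Phi]+F[-\Phi]-2F[0]\le r^2/\tau+G+M,
\end{equation}
where $\|G\|_m\le C\sqrt\tau L^H$ for every $m<\infty$, $M\ge0$, and $\E M\le Cr^2\tau^2L^{2H-4}$.
\end{prop}

Although only the mean of $M$ is controlled, the freedom in $\tau$ and $L$ gives higher moments. Take $\Phi=y$ with $|y|=r\le1$. For $\lambda\ge1$ and $0<\alpha<3/(2H)$, choose $\tau=r^z/\lambda$ and $L=r\lambda^\alpha$. Markov's inequality gives
\begin{equation}
\Prob(\Delta_y\theta>3\lambda r^\chi)\le C\lambda^{-m(3/2-\alpha H)}+C\lambda^{-3-\alpha(4-2H)} .
\end{equation}
For $1\le r\le\pi\sqrt d$ take $\tau=1/\lambda$, which changes only the constants. Choosing $\alpha$ close to $3/(2H)$ and $m$ large, we obtain $P_q(r)\le Cr^\chi$ for all $q<6/H$.

If $H\ge1$, then $6/H>3\ge1/h$. If $H<1$, we use Proposition~\ref{prop:rough} with $a=H$. In either case,
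\begin{equation}
P_q(r)\le Cr^\chi\quad
\begin{cases}\text{for all }q,&h\le0,\\ \text{for all $q\le q_*$, with some }q_*>1/h,&h>0.\end{cases}
\label{eq:P}
\end{equation}
For $h>0$ we may also take $a=1/2$, which gives $P_m(r)\le Cr$ for all $m$. For $q>q_*$, H\"older interpolation between $q_*$ and a large $m$ then gives any exponent below $1+hq_*/q$. Since $hq_*>1$,
\begin{equation}
P_q(r)\le Cr^{\,\omega_q}\quad\text{with some }\omega_q>1+1/q,\qquad\text{whenever }qh>1 .
\label{eq:Phigh}
\end{equation}
These bounds do not use stationarity in time. They hold for any amplitudes $\sigma_p^2\le|p|^{-d-2H}$ and any homogeneous $g$ independent of the later noise, provided the solution has finite moments.

\subsection{Upper bounds}

Lemma~\ref{lem:two} and Eqs.~\eqref{eq:P}, \eqref{eq:Phigh} give the first and last lines of
\begin{equation}
T_q(r)\le C\begin{cases}r^\chi,&qh<1,\\ r^\chi\ln^{1/q}(1/r),&qh=1,\\ r^{1+1/q},&qh>1,\end{cases}
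\label{eq:T}
\end{equation}
for $q\ge1$ and $r\le1/2$. The middle line is derived in App.~\ref{app:crit}. To pass to velocities, let $e$ be a unit vector and $r_j=2^{-j}r$. Telescoping gives
\begin{equation}
\frac{\theta(x+re)-\theta(x)}{r}-e\cdot v(x)=\sum_{j\ge1}\frac{\Delta_{r_je}\theta(x+r_je)}{2r_j}.
\label{eq:tel}
\end{equation}
Mixed differences reduce to symmetric ones through
\begin{equation}
\delta_y\delta_{y'}\theta(x)=\big(\Delta_{(y+y')/2}-\Delta_{(y-y')/2}\big)\theta\big(x+\tfrac12(y+y')\big).
\label{eq:mixed}
\end{equation}
Applying $\delta_y$ to Eq.~\eqref{eq:tel} thus gives $\|\delta_yv\|_q\le C\sum_{j\ge0}T_q(r_j)/r_j$ for $|y|\le r$. This proves the upper bounds in (a) and (b) for $q\ge1$. Jensen's inequality extends them to $q<1$.

\subsection{Lower bounds}

The first lower bound concerns typical fluctuations and the second concerns shocks. Both are proved in App.~\ref{app:low}. Let $\bar S_q(r)$ be the average of $\E|\delta_yv|^q$ over the ball $|y|\le r$.

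\begin{prop}
\label{prop:typ}
If $|y|=r$ lies in the range \eqref{eq:range}, then $\Prob(|\Delta_y\theta|\ge cr^\chi)\ge c$.
\end{prop}

\begin{prop}
\label{prop:shock}
Let $h>0$ and let $r$ lie in the range \eqref{eq:range}. Then $\bar S_q(r)\ge cr$ for $q\ge4$. If $d=1$ and $\beta=-1$, then also $\bar S_3(r)\ge cr\ln(1/r)$.
\end{prop}

Proposition~\ref{prop:typ} completes (a). Since $\Delta_y\theta$ is an average of translates of $y\cdot\delta_yv$, it also gives $S_q(r)\ge cr^{qh}$ for $q\ge1$. For $q<1$, the same bound follows by estimating $S_1$ with H\"older's inequality in terms of $S_q$ and $S_{q'}$, where $1<q'<1/h$.

For $qh>1$ we compare $\bar S_q$ with $S_q$. If $d\ge2$, the sum of two independent uniform vectors of length $r$ has density at least $cr^{-d}$ on the ball $|y|\le r$. The triangle inequality then gives $\bar S_q\le CS_q$. If $d=1$ and $0<y\le r$, then
\[
|\delta_yv(0)|\le|\delta_rv(0)|+(\delta_yv(0))_++(\delta_{r-y}v(y))_+ .
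\]
Adding Eq.~\eqref{eq:tel} at the two ends of an interval expresses $\delta_yv$ as a positive combination of second differences. Hence
\begin{equation}
\bar S_q(r)\le CS_q(r)+C\Pi_q^q,\qquad
\Pi_q=\sup_{0<y\le r}\|(\delta_yv)_+\|_q\le C\sum_{j\ge0}\frac{P_q(r_j)}{r_j}.
\label{eq:Pi}
\end{equation}
By Eq.~\eqref{eq:Phigh}, $\Pi_q^q=o(r)$. In every dimension we therefore have $S_q\ge cr$ when $q\ge4$ and $qh>1$. If $1/h<q<4$, we estimate $S_4$ by H\"older's inequality in terms of $S_q$ and $S_5$. This completes (b).

For $d=1$ and $\beta=-1$ we have $h=1/3$, and Eq.~\eqref{eq:P} gives $\Pi_3^3\le Cr$. Moreover, $\E(\delta_rv)_+=S_1(r)/2\ge cr^{1/3}$. Together with (b), Proposition~\ref{prop:shock} and Eq.~\eqref{eq:Pi}, this proves (d).

\subsection{Kinetic energy spectrum}

By Parseval's identity, $\|\Delta_y\theta\|_2^2=\sum_p(2-2\cos p\cdot y)^2\,\E|\hat\theta_p|^2$. Averaging over $|y|\le1/k$ gives
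\begin{equation}
\sum_{|p|\ge k}\E|\hat\theta_p|^2\le CT_2(1/k)^2\le Ck^{-\min\{2\chi,3\}}\qquad(\chi\neq3/2).
\label{eq:tail}
\end{equation}
This is the upper bound in (c). Now let $|y|=r=1/k$, and sum Eq.~\eqref{eq:tail} over dyadic shells outside the band $[k/\kappa,\kappa k]$. If $\chi<3/2$, these modes contribute at most $C(\kappa^{-2\chi}+\kappa^{2\chi-4})r^{2\chi}$ to $\|\Delta_y\theta\|_2^2$. If $\chi>3/2$, they contribute at most $Cr/\kappa$ to $S_2(r)$. For large $\kappa$, the band must therefore carry at least half of the lower bound in (a) or (b), respectively. This completes the proof of the theorem.

%=====================================================================
\section{Implications for classical and quantum turbulence}
\label{sec:impl}

\subsection{Burgers and KPZ scaling}

Reference~\cite{MGP} labels fixed points by an exponent $\eta_1$, for which $E(k)\sim k^{2d+1-2\eta_1}$. Our theorem gives
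\begin{equation}
\eta_1=d+\min\Big\{\frac{4-d-\beta}{3},\frac32\Big\}.
\end{equation}
In $d=1$ the two models coincide. The one-loop relation $\eta_1=2-\beta/3$, quoted there for $0<\beta\le3/2$, is thus exact for $-3/2<\beta<1$. Its form does not change at $\beta=0$, below which an additional fixed point with undetermined exponents was proposed. Of the family $3/2<\eta_1<3$ found there, all values in $(5/3,5/2]$ are realised. No value above $5/2$ occurs in our range of $\beta$, because shocks then dominate the second moment. For $d\ge2$ the comparison is less direct, since the truncation in Ref.~\cite{MGP} lets the force inject vorticity.

The cascade window $d+1<\eta_1<d+3/2$ corresponds to $-1/2-d<\beta<1-d$. Throughout this window the spectrum has its dimensional exponent, while moments of order above $1/h$ are anomalous. At $\beta=-d$ we obtain $E(k)\asymp k^{-5/3}$, down to the Kolmogorov length $\nu^{3/4}$ if $\Lambda$ is large enough. Part (d) proves the behaviour of the third moments by which Ref.~\cite{MBPF} explained the apparent multiscaling in simulations.

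\subsection{Phase turbulence in a superfluid}

Reference~\cite{MGP} reduces the driven Gross-Pitaevskii equation to Eq.~\eqref{eq:kpz} by treating density fluctuations as a noise acting on the phase. Within that reduction, the occupation numbers scale as $p^{-\zeta}$ with $\zeta=2\eta_1-d$. We find $\zeta=d+8/3$ at $\beta=-d$ and $\zeta=d+2$ at $\beta=1-d$. These are the canonical exponents of the energy and particle cascades in Ref.~\cite{MGP}, with zero anomalous part. This statement concerns the phase equation with prescribed forcing. It neither justifies the reduction nor covers vortices.

%=====================================================================
\section{Summary}

We have proved the equal-time scaling of potential Burgers turbulence for $-2-d<\beta<2-d$ in every dimension. The roughness exponent takes its dimensional value, the structure functions are bifractal for $\chi>1$, and the spectral exponent saturates at $2$. We have not treated time-dependent correlations, or the range $\beta\ge2-d$, which contains the short-range KPZ problem. At the order $q=1/h$ the exponent is determined, but the logarithm is shown to be present only in case (d).

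\appendix

%=====================================================================
\section{One-sided estimates}
\label{app:one}

\subsection{Proof of Proposition \ref{prop:rough}}

Let $\E_s$ average over all the noise at lags below $s$, and put $\theta_s=\E_s\theta$. The paths $y$ and $\psi^s_y$ differ only at these lags. Shift invariance therefore gives
\begin{equation}
\E_sF[x+\psi_y^s]=\theta_s(x+y).
\label{eq:cond}
\end{equation}
By Eq.~\eqref{eq:tilt}, $F[x+\psi^s_y]-|y|^2/2s$ is concave in $y$. Hence $\Delta_y\theta_s\le|y|^2/s$.

To estimate $\theta-\theta_\tau$, let $\mu_{s,x}(p)=\E_s\langle e^{ip\cdot(x+\gamma_s)}\rangle_x$. By the Clark-Ocone formula \cite{Nualart}, the difference between the values of $\theta-\theta_\tau$ at $x+y/2$ and at $x-y/2$ is a stochastic integral in forward time. Its quadratic variation is
\begin{equation}
\int_0^\tau\dd s\sum_p\sigma_p^2\,\big|\mu_{s,x+y/2}(p)-\mu_{s,x-y/2}(p)\big|^2 .
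\label{eq:qv}
\end{equation}
The shift used for Eq.~\eqref{eq:cond} leaves the position at lag $s$ unchanged. It therefore also shows that $\mu_{s,x\pm y/2}(p)=\E_s\langle\varphi\rangle^\pm$. Here $\varphi=e^{ip\cdot(x+\gamma_s)}$, and $\langle\cdot\rangle^\pm$ is the average $\langle\cdot\rangle_x$ reweighted by $e^{\pm\lambda\cdot\gamma_s}$, with $\lambda=y/4\nu s$.

Take two independent copies $\gamma,\gamma'$ under $\langle\cdot\rangle_x$, and put $Z=\gamma_s-\gamma'_s$. By symmetry,
\[
\big|\langle\varphi\rangle^+-\langle\varphi\rangle^-\big|
=\frac{|\langle(\varphi-\varphi')\sinh\lambda\cdot Z\rangle_x|}{\langle\cosh\lambda\cdot Z\rangle_x}
\le|p|\,\big\langle|Z|\tanh(|\lambda||Z|)\big\rangle^{*},
\]
where $\langle\cdot\rangle^*$ is reweighted by $\cosh\lambda\cdot Z$. We now use $t\tanh t\le2\ln\cosh t$, Jensen's inequality, $\cosh^2t\le\cosh2t$, and the convexity of $\cosh\sqrt t$. They give
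\[
\big\langle|Z|\tanh(|\lambda||Z|)\big\rangle^{*}
\le\frac2{|\lambda|}\ln\big\langle\cosh(2|\lambda||Z|)\big\rangle_x
\le\frac2{|\lambda|}\sum_{i=1}^d\ln\big\langle\cosh(2\sqrt d\,|\lambda|Z_i)\big\rangle_x .
\]
Put $r=|y|$ and $y_i=\sqrt d\,re_i$. The $i$th average on the right equals $\langle e^{y_i\cdot\gamma_s/2\nu s}\rangle_x\langle e^{-y_i\cdot\gamma_s/2\nu s}\rangle_x$. Equations~\eqref{eq:tilt} and \eqref{eq:cond} thus yield
\begin{equation}
\big|\mu_{s,x+y/2}(p)-\mu_{s,x-y/2}(p)\big|\le|p|R_s,\qquad
R_s=4d^2r+\frac{4s}{r}\sum_i|\Delta_{y_i}\theta_s(x)| .
\end{equation}
Since $\E_s$ contracts $L^q$, we have $\|R_s\|_q\le C[r+sT_q(\sqrt d\,r)/r]$. Since $a\le H$ and $a<1$, we have $\sum_p\sigma_p^2\min(4,|p|^2R^2)\le CR^{2a}$. The Burkholder-Davis-Gundy and Minkowski inequalities, applied to Eq.~\eqref{eq:qv}, now give
\begin{equation}
\|(\Delta_y\theta)_+\|_{q/a}\le\frac{r^2}\tau+C\sqrt\tau\Big[r+\frac\tau rT_q(\sqrt d\,r)\Big]^a .
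\end{equation}
Let $Q=\sup_rr^{-\chi_a}T_q(r)$, which is finite because $\theta$ is smooth with finite moments. Choosing $\tau=\min(r,1)^{2-\chi_a}$ for $r\le\pi\sqrt d$ gives $P_{q/a}(r)\le C(1+Q)^ar^{\chi_a}$. As $P_q\le P_{q/a}$ and $\chi_a<1+1/q$, Lemma~\ref{lem:two} implies $Q\le C(1+Q)^a$. Because $a<1$, it follows that $Q\le C$. \qed

\subsection{Proof of Proposition \ref{prop:shell}}

Write $\Phi=\psi^\tau_y+\phi$ with $y=\Phi_1$. Then $|\phi|\le2r$, and $\phi$ vanishes on $[\tau,1]$. Split the noise at lags below $\tau$ into $W^>$, with $|p|>1/L$, and the remainder $W^<$.

Define $\tilde F_\pm$ like $F[\pm\Phi]$, but omit the shift $\pm\phi$ from the argument of $W^>$. Given everything except $W^>$, the variables $\tilde F_\pm$ and $F[\pm\Phi]$ have the same law. By Gaussian concentration, as in Eq.~\eqref{eq:conc}, the sum $G_*=\sum_\pm(F[\pm\Phi]-\tilde F_\pm)$ obeys $\|G_*\|_m\le C\sqrt\tau L^H$.

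In $\tilde F_\pm$, remove $\pm\psi_y^\tau$ by the Cameron-Martin formula, and apply Jensen's inequality with respect to $\langle\cdot\rangle_0$. The terms linear in $y$ cancel in the sum, so
\begin{equation}
\tilde F_++\tilde F_--2F[0]\le\frac{r^2}{\tau}+Y,\qquad
Y=\Big\langle\int_0^\tau\Delta_{\phi_s}\dd W^<(s,\gamma_s)\Big\rangle_0 .
\end{equation}
Divide $W^<$ into shells $1/2L_j<|p|\le1/L_j$, with $L_j=2^jL$ and $j\ge0$. On shell $j$, the operator $\Delta_{\phi_s}$ multiplies the mode $p$ by $2\cos p\cdot\phi_s-2=-\epsilon_jw_p(s)$, where $\epsilon_j=4r^2/L_j^2$ and $0\le w_p\le1$.

Let $F_j(\lambda)$ be $F[0]$ with the amplitudes in shell $j$ multiplied by $1+\lambda w_p(s)$. This function is concave in $\lambda$, so
\[
Y=-\sum_j\epsilon_jF_j'(0)\le\sum_j\epsilon_j\,[F_j(0)-F_j(1)] .
\]
Let $\E^j$ average over shell $j$ at lags below $\tau$. Write $F_j(0)-F_j(1)=G_j+M_j$, where $M_j=\E^j[F_j(0)-F_j(1)]$. Concentration gives $\|G_j\|_m\le C\sqrt\tau L_j^H$. Gaussian integration by parts gives
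\begin{equation}
M_j=\frac1{2\nu}\int_0^1\dd\lambda\int_0^\tau\dd s\sum_{p\in\text{shell }j}\sigma_p^2\,w_p(1+\lambda w_p)\,
\E^j\Big[1-\big|\langle e^{ip\cdot\gamma_s}\rangle^{(\lambda)}\big|^2\Big]\ge0,
\end{equation}
where the path average is that of $F_j(\lambda)$. The bracket is at most the variance of $p\cdot\gamma_s$ under this average. The modified noise is still shift invariant, so Eq.~\eqref{eq:thermal} applies and cancels the factor $1/2\nu$:
\[
\E M_j\le\tau^2\sum_{p\in\text{shell }j}\sigma_p^2|p|^2\le C\tau^2L_j^{2H-2}.
\]
Finally, set $G=G_*+\sum_j\epsilon_jG_j$ and $M=\sum_j\epsilon_jM_j$. The bounds on the terms are geometrically summable because $H<2$. \qed

%=====================================================================
\section{The critical order}
\label{app:crit}

Let $q=1/h>1$, and use the notation of Lemma~\ref{lem:two}. Put $q'=\max\{1,(q-1)q_*/(q_*-1)\}$, which is less than $q$. Equations~\eqref{eq:nj}, \eqref{eq:bj} and \eqref{eq:P}, used at the orders $q_*$ and $q'$, give
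\[
\|(X_j)_-\|_{q_*}+\|(X_j)_+\|_{q'}\le C2^{jh}r^\chi .
\]
Raise Eq.~\eqref{eq:super} to the power $q$, and use $(A+B)^q\le A^q+C(A^{q-1}B+B^q)$ together with H\"older's inequality. The result is
\[
2b_j^q\le b_{j+1}^q+C2^jr^{q\chi}.
\]
Iterate this up to $J=\lceil\log_2(1/r)\rceil$. Since $P_q(r)\le C\min(r,1)^\chi$ and $\chi>1$, all $n_l$ are at most $Cr$, and so is $b_J$. As $q\chi=q+1$, we obtain $b_0^q\le2^{-J}b_J^q+CJr^{q\chi}\le Cr^{q\chi}\ln(1/r)$. This is the middle line of Eq.~\eqref{eq:T}.

%=====================================================================
\section{Lower estimates}
\label{app:low}

\subsection{Proof of Proposition \ref{prop:typ}}

We show that paths from $0$ and $\pm y$ stay nearly parallel for a short time, so that the recent noise leaves a definite imprint on $N=\Delta_y\theta(0)$. Let $u=\epsilon r^z$, with a small constant $\epsilon$ to be fixed. Let $\mathcal S=\{p:|p|\le2/r,\ |p\cdot y|\ge1\}$. In the range \eqref{eq:range}, $\sum_{\mathcal S}\sigma_p^2\asymp r^{2H}$. Let $\E'$ average over these modes at lags below $u$.

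Fix $s\le u$, a unit vector $e$ and $\ell=\sqrt\epsilon\,r$. Write $\psi=\psi^s_{\ell e}$ and $D(x)=\langle\gamma_s\rangle_x$. By Eq.~\eqref{eq:tilt} and Jensen's inequality, the two variables
\[
F[x]-F[x\pm\psi]+\ell^2/2s\mp(\ell/s)\,e\cdot D(x)
\]
are non-negative. Their sum has mean $\ell^2/s$. Hence
\begin{equation}
\big\|e\cdot D(x)-(s/\ell)\,(F[x]-F[x+\psi])\big\|_1\le2\ell .
\label{eq:D}
\end{equation}
Apply Proposition~\ref{prop:shell} with $\tau=r^z$ and $L=r$ to the paths $(y\pm\psi)/2$. The second differences of $F$ have mean zero, so the bound on their positive parts bounds their $L^1$ norms by $Cr^\chi$. By the identity \eqref{eq:mixed} on path space,
\[
\|F[y+\psi]-F[y]-F[\psi]+F[0]\|_1\le Cr^\chi,
\]
and likewise for $-y$. Since $sr^\chi/\ell\le\ell$, Eq.~\eqref{eq:D} gives $\|D(\pm y)-D(0)\|_1\le C\ell$.

In the same way, Eqs.~\eqref{eq:D} and \eqref{eq:conc} give $\|D(0)-\E'D(0)\|_1\le C\ell$. Equation~\eqref{eq:thermal} and $\nu\le r^\chi$ give $\E\langle|\gamma_s-D(x)|\rangle_x\le C\ell$. With $D_*=\E'D(0)$, we conclude that
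\begin{equation}
\E\langle|\gamma_s-D_*|\rangle_x\le C\sqrt\epsilon\,r\qquad(x=0,\pm y).
\label{eq:par}
\end{equation}

The variance of a Gaussian functional is at least the squared norm of its mean derivative. Therefore
\[
\E'(N-\E'N)^2\ge\int_0^u\dd s\sum_{p\in\mathcal S}\sigma_p^2\,|\E'I_s(p)|^2,\qquad
I_s(p)=\sum_\pm\langle e^{ip\cdot(\gamma_s\pm y)}\rangle_{\pm y}-2\langle e^{ip\cdot\gamma_s}\rangle_0 .
\]
By Eq.~\eqref{eq:par}, $\E'I_s(p)$ is within $C\sqrt\epsilon$ in $L^1$ of $e^{ip\cdot D_*}(2\cos p\cdot y-2)$. On $\mathcal S$, the modulus of this expression is at least $2-2\cos1$. For a small fixed $\epsilon$ we thus have $\E(N-\E'N)^2\ge cr^{2\chi}$.

Let $N'$ be obtained from $N$ by resampling the noise averaged by $\E'$. Then $\|N-N'\|_2\ge cr^\chi$, while Eq.~\eqref{eq:conc} gives $\|N-N'\|_4\le Cr^\chi$. By the Paley-Zygmund inequality, $\Prob(|N-N'|\ge cr^\chi)\ge c$. As $N$ and $N'$ have the same law, the claim follows. \qed

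\subsection{Proof of Proposition \ref{prop:shock}}

We create a steep ridge in $\theta$ by a pulse in the noise. The upper bounds force the ridge to decay, and we show that this requires velocity jumps on the scale $r$.

\emph{Step 1: coarse graining.} Let $\rho$ be an even probability density supported in $|x|\le1/2$, with smooth square root. A bar on a field denotes convolution with $r^{-d}\rho(\cdot/r)$. Put $\Theta=\overline{|v|^2}-|\bar v|^2$. Then
\begin{equation}
\dd\bar\theta=\big(\nu\nabla\cdot\bar v-\tfrac12|\bar v|^2-\tfrac12\Theta\big)\dd t+\dd\bar W,\qquad
|\nabla\cdot\bar v|\le C\Theta^{1/2}/r,
\label{eq:cg}
\end{equation}
where the inequality is Cauchy-Schwarz. Let $\Theta^*$ be the maximum of $\Theta$ on the $x_1$ axis. Write $\Theta$ as a double average of squared velocity differences, and apply Jensen's inequality. For $\Theta^*$, extend the integration to a tube around the axis, of volume $Cr^{d-1}$. For $q\ge2$ this gives
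\begin{equation}
\E\Theta^{q/2}\le C\bar S_q(r),\qquad \E(\Theta^*)^{q/2}\le C\bar S_q(r)/r .
\label{eq:Theta}
\end{equation}
For the first claim it thus suffices to prove $\E(\Theta^*)^2\ge c$.

\emph{Step 2: velocities along a line.} Fix $m>\max(2,1/h)$ and $1+1/m<\omega<\omega_m$. For a smooth, homogeneous, periodic field with finite moments, put
\[
A_i=\sup_{\ell>0}\ell^{-\omega}\|(\Delta_{\ell e_i}\theta)_+\|_m,\qquad
V_i=\big\|\max_{x_1}|v_i(x_1e_1)|\big\|_m .
\]
Use Eq.~\eqref{eq:tel} with $e=\pm e_i$ over a full period, so that the difference quotient vanishes. With $\ell_j=2\pi2^{-j}$, this gives $V_i\le\sum_{j\ge1}\ell_j^{-1}\|\max_{x_1}(\Delta_{\ell_je_i}\theta)_+\|_m$.

Replace each maximum by one over a grid of spacing $\eta\ell_j^{1+\varsigma}$, where $0<\eta\le1$ and $\varsigma>0$. The error has norm at most $4\eta\ell_j^{1+\varsigma}V_1$. The maximum over the grid has norm at most $C(\eta\ell_j^{1+\varsigma})^{-1/m}A_i\ell_j^\omega$. For small $\varsigma$ both series converge, and
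\begin{equation}
V_i\le C\eta V_1+C\eta^{-1/m}A_i .
\label{eq:trace}
\end{equation}
Taking $i=1$ and $\eta$ small gives $V_1\le CA_1$.

We also need $\|\max_x|g|\|_m\le C$ for the stationary potential $g$. Proposition~\ref{prop:rough} with $a=1/2$ and Lemma~\ref{lem:two} give $T_n(\ell)\le C\ell$ for all $n$. By Bernstein's inequality, the maximum of the dyadic Fourier block of $g$ at wave number $k$ has $L^n$ norm at most $Ck^{d/n-1}$. These bounds are summable for $n>d$. Replacing $g$ by zero changes $F$ by at most $\max|g|$, so Eq.~\eqref{eq:conc} also gives $\|F[\Phi]-\E F[\Phi]\|_m\le C$.

\emph{Step 3: creating the ridge.} Let $U(x)=K\cos(x_1-b)$, with an independent uniform phase $b$. Put $t_1=\epsilon/K$ and $t_2=1/(\epsilon K)$. We will fix $\epsilon$ small and then $K$ large, so that $t_2\le1$. Let $\theta^K$ coincide with the stationary solution $\theta$ until time $0$. Afterwards, let it solve Eq.~\eqref{eq:kpz} with the same noise, and with the additional term $(U/t_1)\dd t$ during $[0,t_1]$. Define
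\[
\mathcal M(t)=\E\big[\max_{x_1}\bar\theta^K(t,x_1e_1)-\bar\theta^K(t,0)\big].
\]
At time $2t_1$,
\[
\theta^K(x)-\theta(x)=-2\nu\ln\Big\langle\exp\Big[-\frac1{2\nu t_1}\int_{t_1}^{2t_1}U(x+\gamma_s)\,\dd s\Big]\Big\rangle_x .
\]
As $U$ is $K$-Lipschitz in $x_1$, the inequalities of Jensen and H\"older give
\[
|\theta^K-\theta-U|(x)\le\frac1{t_1}\int_{t_1}^{2t_1}2\nu\ln\big\langle e^{K|e_1\cdot\gamma_s|/2\nu}\big\rangle_x\,\dd s .
\]
Use $e^{|t|}\le e^t+e^{-t}$, Eq.~\eqref{eq:tilt} with $y=\pm Kse_1$, and the last bound of Step 2. They show that the right-hand side, which does not involve $b$, has mean at most $K^2t_1+C=\epsilon K+C$. Evaluating $\bar\theta^K$ at $x_1=b$ yields
\begin{equation}
\mathcal M(2t_1)\ge K\cos\tfrac12-2\epsilon K-C\ge K/2 .
\label{eq:M1}
\end{equation}

\emph{Step 4: decay of the ridge.} Let $t\in[2t_1,t_2]$ and $T=t-t_1$. The field $T\theta^K(t_1+Tt',x)$ solves Eq.~\eqref{eq:kpz} for $0\le t'\le1$, with viscosity $\nu T$ and amplitudes $T^{3/2}\sigma_p$. Its initial value is homogeneous and independent of the later noise. By Eq.~\eqref{eq:Phigh} and the remark after it, $\theta^K(t)$ satisfies $P_m(\ell)\le C\ell^{\omega_m}/T$. Hence $V_1\le CA_1\le C/T$, and for small $\epsilon$,
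\begin{equation}
\mathcal M(t_2)\le\pi V_1\le C\epsilon K\le K/4 .
\label{eq:M2}
\end{equation}

The transverse velocities are smaller. If $g$ is replaced by zero, the mean of $\theta^K$ given $b$ depends only on $x_1$. Step 2 and concentration therefore give $\|\Delta_{\ell e_i}\theta^K\|_m\le C$ for $i\ge2$, uniformly in $K$. Thus
\[
A_i\le C\sup_\ell\ell^{-\omega}\min(1,\ell^{\omega_m}/T)\le CT^{-\omega/\omega_m}.
\]
Since $\omega<\omega_m$, Eq.~\eqref{eq:trace} shows that $V_i=o(K)$ for $i\ge2$, as $K\to\infty$ at fixed $\epsilon$. This holds uniformly in $t$, $\nu$ and $\Lambda$.

\emph{Step 5: the decay requires shocks.} At a maximum of $\bar\theta^K$ along the axis, $\bar v_1=0$. The later maximum is at least the later value at this same point, and the noise increment there has mean zero. Moreover, $\E\bar\theta^K(t,0)$ is non-increasing for $t\ge t_1$. Since $r\ge\nu$, Eq.~\eqref{eq:cg} bounds the lower right derivative of the continuous function $\mathcal M$ from below by
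\[
-\tfrac12\sum_{i\ge2}V_i^2-\E\Theta^*[\theta^K]-C .
\]
Suppose that $\E\Theta^*[\theta^K]\le1$ throughout $[2t_1,t_2]$. Then $\mathcal M$ could decrease by only $t_2\,o(K^2)=o(K)$, contradicting Eqs.~\eqref{eq:M1} and \eqref{eq:M2}. Hence, for a fixed $K$ independent of $r$, $\nu$ and $\Lambda$, we have $\E\Theta^*[\theta^K]>1$ at some time.

Given $b$, the pulse is a Cameron-Martin shift of $B_{e_1}$ and $B'_{e_1}$. Its density has $L^2$ norm $e^{K^2/2t_1}$. The Cauchy-Schwarz inequality therefore gives $\E(\Theta^*)^2\ge e^{-K^2/t_1}$ in the stationary state, which proves the first claim.

\emph{Step 6: the logarithm.} For $d=1$, stationarity of $\E\bar v^2$ and It\^o's formula give the coarse-grained K\'arm\'an-Howarth relation, cf.~Ref.~\cite{MBPF},
\[
\sum_{0<|p|\le\Lambda}\hat\rho(rp)^2|p|^\beta=2\nu\,\E(\partial_x\bar v)^2-\E[\Theta\,\partial_x\bar v].
\]
For $\beta=-1$ the left-hand side is at least $c\ln(1/r)$. By Eqs.~\eqref{eq:cg} and \eqref{eq:Theta} and the upper bounds of Sect.~\ref{sec:scaling}, the right-hand side is at most $C\nu r^{-4/3}+C\bar S_3(r)/r$. Since $r\ge\nu^{3/4}$, the second claim follows. \qed

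%=====================================================================
\end{document}
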